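# The first moment of Artin L-functions of non-Galois cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally an asymptotic formula for the first moment of $\zeta_K(1/2)$ over non-Galois cubic fields $K$ ordered by discriminant. This answers a question of Shankar, Södergren and Templier. The smoothed moment has main terms of orders $X\log X$ and $X^{5/6}\log X$, and error $O(X^{3/4+\varepsilon})$. We also prove the Lindelöf bound on average for the second moment, and deduce that $\zeta_K(1/2)<0$ for $\gg X^{1-\varepsilon}$ fields with $|D_K|\le X$.

## 1. Introduction

For a cubic field $K$ of discriminant $D_K$, put $L(s,K)=\zeta_K(s)/\zeta(s)$ and $K_p=K\otimes\mathbb Q_p$. Fix a sign $\pm$ and a finite set of primes $S\supseteq\{2,3\}$. For $p\in S$ fix a nonempty set $\Sigma_p$ of étale cubic $\mathbb Q_p$-algebras. For $p\notin S$ let $\Sigma_p$ contain all of them. Let $\mathcal F$ be the set of isomorphism classes of non-Galois cubic fields with $\pm D_K>0$ and $K_p\in\Sigma_p$ for all $p$.

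### Previous results

Shankar, Södergren and Templier [SST, §1] ask for an asymptotic formula for
$$\sum_{K\in\mathcal F,\ |D_K|\le X}L(\tfrac12,K)$$
and record the question as open. They treat the smoothed sum in families where some prime is required to be inert. There they prove the upper bound $O(X^{29/28})$. They obtain an asymptotic formula only conditionally, assuming the Lindelöf hypothesis or the nonnegativity of all the central values.

Unconditionally, they show that $\zeta_K(1/2)<0$ for $\gg X^{64/95-\varepsilon}$ fields with $|D_K|\le X$. Their exponent comes from a subconvexity bound, and becomes $1$ under the Lindelöf hypothesis. Under GRH, Ahlquist [A] recently proved nonvanishing for at least 75% of non-Galois cubic fields.

### New results

The following results are unconditional.

**Theorem 1.** There are linear polynomials $P_1,P_{5/6}$ with positive leading coefficients, given in (7.2), such that for $W\in C_c^\infty(0,\infty)$ and $\varepsilon>0$,
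$$\sum_{K\in\mathcal F}L(\tfrac12,K)\,W\Big(\frac{|D_K|}X\Big)=\int_0^\infty W\Big(\frac xX\Big)\Big(P_1(\log x)+\frac{P_{5/6}(\log x)}{x^{1/6}}\Big)dx+O(X^{3/4+\varepsilon}).$$
Moreover, for some $\delta>0$,
$$\sum_{K\in\mathcal F,\ |D_K|\le X}L(\tfrac12,K)=\int_0^XP_1(\log x)\,dx+O(X^{1-\delta}).$$

**Theorem 2.** For every $\varepsilon>0$ there is $A$ such that, summing over all cubic fields,
$$\sum_{|D_K|\le X}|L(\sigma+it,K)|^2\ll X^{1+\varepsilon}(1+|t|)^A\qquad(\sigma\ge\tfrac12).$$

**Corollary 3.** For large $X$, there are $\gg X^{1-\varepsilon}$ fields $K\in\mathcal F$ with $|D_K|\le X$ and $\zeta_K(1/2)<0$.

### Method

We use the idea of Čech's work on quadratic characters [C]. He keeps the sieve inside the Euler factors of a double Dirichlet series, and treats the variable $2w$ through which it enters as an independent variable $t$. He applies a functional equation valid without the sieve, factors $L$-functions out of the dual series, and uses Bochner's theorem as in [DGH]. We do this for the sieve from cubic rings to maximal orders (§6).

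Two further ingredients are needed.

The first is a functional equation whose dual side again involves $L(s,K)$ (§3). We obtain it by composing Shintani's functional equation with O'Dorney's method of reflection [O]. Ahlquist [A] uses a related duality under GRH.

The second is Theorem 2, which replaces the Lindelöf hypothesis and the quadratic large sieve used in [C]. Its proof (§5) enlarges the family by positivity so that the dual family becomes shorter. This device is due to Heath-Brown [HB]; see also [L].

Implied constants may depend on the family, the test functions, and fixed exponents such as $\varepsilon$, but never on $K$ or $p$. The values of $\varepsilon$ and $A$ may change between occurrences.

## 2. Known results that we use

### 2.1. Algebras and L-functions

From now on $K$ may be any étale cubic $\mathbb Q$-algebra. There are $O(Y)$ of these with $|D_K|\le Y$. We write $\sum^*_K$ for a sum over isomorphism classes with weight $1/|\mathrm{Aut}\,K|$, and $\sum_K^\pm$ for its part with $\pm D_K>0$. The subscripts "fld" and "red" restrict a sum to fields and to non-fields.

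The Euler factor of $L(s,K)=\zeta_K(s)/\zeta(s)$ is $L_p(s)=(1-\lambda p^{-s}+\chi p^{-2s})^{-1}$. Here $\lambda=\lambda_K(p)$ and $\chi$ depend on the splitting type of $p$:

| type | $(111)$ | $(12)$ | $(3)$ | $(1^21)$ | $(1^3)$ |
|---|---|---|---|---|---|
| $\lambda$ | $2$ | $0$ | $-1$ | $1$ | $0$ |
| $\chi$ | $1$ | $-1$ | $1$ | $0$ | $0$ |

If $K$ is a field, then $L(s,K)$ is entire and
$$L(s,K)=|D_K|^{1/2-s}\mathcal X(s)L(1-s,K),\qquad \mathcal X(s)=\frac{\Gamma_\pm(1-s)}{\Gamma_\pm(s)},\tag{2.1}$$
where $\Gamma_+(s)=\pi^{-s}\Gamma(s/2)^2$ and $\Gamma_-(s)=(2\pi)^{-s}\Gamma(s)$. The convexity bound gives $L(\frac12+it,K)\ll |D_K|^{1/4+\varepsilon}(1+|t|)$.

The non-fields correspond to fundamental discriminants $d=D_K$, including $d=1$. For them $L(s,K)=\zeta(s)L(s,\chi_d)$. By [HB, Theorem 2] and Hölder's inequality,
$$\sum_{1<|d|\le Y}|L(\sigma+it,\chi_d)|\ll Y^{1+\varepsilon}(1+|t|)\qquad(\sigma\ge\tfrac12).\tag{2.2}$$

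### 2.2. Shintani zeta functions

Let $V$ be the space of binary cubic forms. Over $\mathbb Z$, $\mathbb Z_p$ or $\mathbb F_p$, cubic rings correspond to orbits for the twisted action of $\mathrm{GL}_2$ on $V$.

A *weight* $\phi=(\phi_p)$ is a family of locally constant invariant functions on the $V(\mathbb Z_p)$, almost all equal to $1$. Summing over the orders $R$ of $K_p$, put
$$\eta_{\phi_p}(K;x)=\sum_R\phi_p(R)\,x^{v_p([\mathcal O_{K_p}:R])}.$$
Shintani's series, which counts cubic rings with weight $\phi$, is
$$\xi^\pm(w,\phi)=\sum\nolimits_K^\pm|D_K|^{-w}\prod_p\eta_{\phi_p}(K;p^{-2w})\qquad(\Re w>1).$$
The following three facts are due to Shintani [Sh], Datskovsky–Wright [DW] and F. Sato; see [TT, §§4, 8].

**(S1)** The function $(w-1)(w-\frac56)\xi^\pm(w,\phi)$ is entire and polynomially bounded in vertical strips.

**(S2)** Suppose that $\phi_p$ is defined modulo $p^{k_p}$, and put $m=\prod p^{k_p}$. Let $[f,g]=f_4g_1-\frac13f_3g_2+\frac13f_2g_3-f_1g_4$. Put
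$$\hat\phi_p(g)=p^{-4k_p}\sum_{f\bmod p^{k_p}}\phi_p(f)\exp(2\pi i[f,g]/p^{k_p})$$
if $g_2,g_3\in3\mathbb Z_p$, and $\hat\phi_p(g)=0$ otherwise. Then the column vector $\xi=(\xi^+,\xi^-)$ satisfies $\xi(1-v,\phi)=m^{4v}\mathbf M(v)\xi(v,\hat\phi)$, where
$$\mathbf M(v)=\frac{3^{6v-2}}{2\pi^{4v}}\Gamma(v)^2\Gamma(v-\tfrac16)\Gamma(v+\tfrac16)\begin{pmatrix}\sin2\pi v&\sin\pi v\\3\sin\pi v&\sin2\pi v\end{pmatrix}.$$

**(S3)** The quantity
$$c_\kappa\prod_p\mathbb E_{\kappa,p}\big[\eta_{\phi_p}(\,\cdot\,;p^{-2\kappa})\big]$$
equals $\lim_{w\to1^+}(w-1)\xi^\pm_{\rm fld}(w,\phi)$ when $\kappa=1$. It equals $\operatorname{Res}_{w=5/6}\xi^\pm(w,\phi)$ when $\kappa=5/6$.

The case $\kappa=1$ also follows from the Davenport–Heilbronn theorem with local conditions. In (S3),
$$c_1=\frac{C^\pm}{12\zeta(3)},\qquad c_{5/6}=\frac{2\sqrt{C^\pm}\,\zeta(1/3)}{3\Gamma(2/3)^3\zeta(5/3)},\qquad C^+=1,\quad C^-=3.$$
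The expectations $\mathbb E_{1,p}$ and $\mathbb E_{5/6,p}$ are over étale cubic $\mathbb Q_p$-algebras, for the probability measures giving the two local densities in [BTT, Theorem 1.3]. Every algebra has positive mass.

For $\kappa=1$ the five splitting types have masses proportional to $\frac16,\frac12,\frac13,\frac1p,\frac1{p^2}$. For $\kappa=5/6$, multiply these by $1+\lambda p^{-1/3}+\chi^2p^{-2/3}$ and renormalize [BTT, Table 1]. Hence
$$\mathbb E_{1,p}\lambda=O(p^{-1}),\qquad\mathbb E_{5/6,p}\lambda=p^{-1/3}+O(p^{-1}),\qquad\mathbb E_{\kappa,p}\chi^2=1+O(p^{-1}).\tag{2.3}$$

### 2.3. Poisson summation in Galois cohomology

Let $M$ be a finite Galois module with Tate dual $M'$. For each place $\ell$, let $F_\ell$ be a function on $H^1(\mathbb Q_\ell,M)$. Assume that almost every $F_\ell$ is the indicator $\mathbf 1_{\rm ur}$ of the unramified classes. Using the Tate pairing, put
$$F_\ell^\dagger(b)=|H^0(\mathbb Q_\ell,M)|^{-1}\sum_aF_\ell(a)\langle a,b\rangle.$$
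Then [AO, §2]
$$\frac1{|H^0(\mathbb Q,M)|}\sum_{a\in H^1(\mathbb Q,M)}\prod_\ell F_\ell(a)=\frac1{|H^0(\mathbb Q,M')|}\sum_{b\in H^1(\mathbb Q,M')}\prod_\ell F_\ell^\dagger(b).\tag{2.4}$$

### 2.4. Tubes

Call a holomorphic function on a tube $B+i\mathbb R^n$ *moderate* if it is polynomially bounded over each compact subset of $B$. If $B$ is open and connected, Bochner's theorem [H, Theorem 2.5.10] extends every holomorphic function on this tube to its convex hull.

A moderate function $f$ has a moderate extension. To see this, take a connected open $B'\Subset B$. For large $C$ and $A$, the function $g=f/\prod_j(z_j+C)^A$ is bounded over $B'$. Bochner's theorem applied to $1/(g-a)$, for $|a|>\sup|g|$, shows that $g$ has the same bound over the convex hull of $B'$. These hulls exhaust the hull of $B$.

## 3. A self-dual functional equation

Let $p\ge5$. For $f\in V(\mathbb F_p)$, let $\omega_j(f)$ count the points of $\mathbb P^1(\mathbb F_p)$ where $f$ vanishes to order at least $j$. Put
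$$\lambda=\omega_1-1,\qquad\chi=\Big(\frac{\operatorname{Disc}f}p\Big).$$
On maximal orders these agree with §2.1. Note that $\lambda(0)=p$.

Let $\mathbf 1_0$ be the indicator of $f=0$. Let $T$ be the indicator of the forms that are zero or have a triple root. Checking the six orbits gives
$$\omega_2=1-\chi^2+p\mathbf 1_0,\qquad\omega_3=T+p\mathbf 1_0,\qquad\lambda^2=\lambda+\chi+\chi^2+(p^2-p)\mathbf 1_0.\tag{3.1}$$

**Lemma 4.** We have $\hat\lambda=p^{-1}T$ and $\hat T=p^{-3}\lambda$. Also $\hat\chi=\epsilon_pp^{-2}\chi$ with $|\epsilon_p|=1$, and
$$\widehat{\chi^2}=p^{-3}-p^{-2}+p^{-2}\chi^2+(1-p^{-1})\mathbf 1_0.$$

*Proof.* The forms vanishing to order at least $j$ at a given point make up a subspace of codimension $j$. Its annihilator consists of the forms vanishing to order at least $4-j$ there. Thus $\hat\omega_j=p^{-j}\omega_{4-j}$ for $j=1,2,3$. Since $\hat1=\mathbf 1_0$ and $\hat{\mathbf 1}_0=p^{-4}$, this gives every formula except that for $\hat\chi$.

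The functions $1,\mathbf 1_0,\omega_1,\omega_2,\omega_3$ span a Fourier-stable hyperplane in the six-dimensional space of invariant functions. The orbits $(111),(12),(3)$ have sizes in the ratio $1:3:2$, so $\chi$ is orthogonal to this hyperplane. Plancherel's formula finishes the proof. ∎

In the next lemma both sides of each identity are functions of the algebra $K_p$.

**Lemma 5.** We have $\eta_\chi=\chi$, $\eta_{\chi^2}=\chi^2$ and $\eta_{\mathbf 1_0}=x^2\eta_1$. With $c=(1-x)^{-1}(1-px^3)^{-1}$, we also have:

| | unramified | $(1^21)$ | $(1^3)$ |
|---|---|---|---|
| $\eta_1/c$ | $1+x^2+x\lambda$ | $1+x$ | $1$ |
| $\eta_\lambda/c$ | $x+px^2+\lambda$ | $1+px^2$ | $px^2$ |
| $\eta_T/c$ | $x^2+px^3+px^4\lambda$ | $x+px^3$ | $1$ |

Moreover,
$$\begin{aligned}1&=(1-x)(\eta_1-x\eta_\lambda),\\ \lambda&=(1-x)(\eta_\lambda-px^2\eta_1)-x\eta_{\chi^2},\\ \mathbf 1_{(1^21)}&=\eta_1-\eta_{\chi^2}-\eta_T-\frac x{1-x}(\lambda+\chi^2).\end{aligned}\tag{3.2}$$

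*Proof.* An order of unit discriminant is maximal. The orders whose form vanishes modulo $p$ are the rings $\mathbb Z_p+pR$, and such a ring has index $p^2$ in $R$. This proves the first three formulas.

The first row is the local form of the Datskovsky–Wright formula [DW]
$$\sum_{R\subseteq\mathcal O_K}[\mathcal O_K:R]^{-s}=\zeta(2s)\zeta(3s-1)\zeta_K(s)/\zeta_K(2s).$$

Next count pairs of orders $R'\subset R$ of index $p$, using [BST, Propositions 15, 16]. An order $R$ has $\omega_1(R)$ such suborders. The number of such overorders of $R'$ is:

- $0$, if $R'$ is maximal;
- $1$, if $R'$ is nonmaximal and its form is nonzero modulo $p$;
- $\omega_1(R'')$, if $R'=\mathbb Z_p+pR''$.

Therefore
$$x\eta_{\omega_1}=(\eta_1-1-x^2\eta_1)+x^2\eta_{\omega_1}.$$
This is the first identity in (3.2), and it gives the second row. The first two rows give the second identity.

Finally, $\eta_1-\eta_{\chi^2}-\eta_T$ counts the orders $\mathbb Z_p\times R_2$, where $R_2$ is a quadratic order of nonunit discriminant. A quadratic étale algebra has one order of each index $p^j$. So the count is $(1+\lambda)x/(1-x)$, $1/(1-x)$ and $0$ in the three columns. This gives the third row and the third identity. ∎

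Let $\mathcal B=\{1,\lambda,\chi,\chi^2,\lambda^2,T\}$. For $\phi\in\mathcal B$, define an exponent $e(\phi)$ and a function $\phi^\vee(K;x)$ of the splitting type:

| $\phi$ | $e(\phi)$ | $\phi^\vee$ |
|---|---|---|
| $1$ | $0$ | $\eta_1$ |
| $\lambda$ | $1$ | $\eta_\lambda$ |
| $\chi$ | $2$ | $\epsilon_p(\frac{-3}p)\chi$ |
| $\chi^2$ | $2$ | $\chi^2+(p^{-1}-1+(p^2-p)x^2)\eta_1$ |
| $\lambda^2$ | $2$ | $px\eta_\lambda+\chi^\vee+(\chi^2)^\vee+(1-p^{-1})\eta_1$ |
| $T$ | $3$ | $\eta_T$ |

For $|x|\le1/p$, Lemma 5 and (3.1) give
$$\eta_1=1+O(|x|),\qquad\eta_\lambda=\lambda+O(|x|),\qquad\eta_\phi,\ \phi^\vee=O(1)\quad(\phi\in\mathcal B).\tag{3.3}$$

**Proposition 6.** Let $\phi$ be a weight with $\phi_p\in\mathcal B$ for $p\notin S$. For $\Re v>1$,
$$\xi^\pm(1-v,\phi)=\sum\nolimits_K^*\frac{G(K;v)}{|D_K|^v}\prod_{p\notin S}p^{e(\phi_p)(2v-1)}\phi_p^\vee(K;p^{-2v}).$$
The function $G$ is independent of $(\phi_p)_{p\notin S}$. It depends on $K$ only through the sign of $D_K$ and $(K_p)_{p\in S}$. It is moderate on $\Re v>1/2$ and vanishes at $v=1$.

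*Proof.* By (S2), the left side is $\sum_K^*\prod_\ell F_\ell(K)$. Here $F_\infty$ is an entry of $\mathbf M(v)$, and
$$F_p=p^{4k_pv}|D_K|_p^v\,\eta_{\hat\phi_p}(K;x),\qquad x=p^{-2v}.$$
For $p\notin S$ we take $k_p=0$ if $\phi_p=1$, and $k_p=1$ otherwise.

*The global step.* For a fundamental discriminant $d$, let $M_d$ be $\mathbb Z/3$ with Galois action through $\chi_d$. Homomorphisms from the Galois group to $S_3$ with sign character $\chi_d$ are the cocycles with values in $M_d$. An algebra $K$ arises from $6/|\mathrm{Aut}\,K|$ homomorphisms, and a cohomology class contains $3/|H^0(\mathbb Q,M_d)|$ cocycles. So the part of $\sum_K^*$ with sign character $\chi_d$ is half the left side of (2.4). Locally, too, an algebra with given sign character corresponds to a class up to sign.

The dual of $M_d$ is the module attached to $\mathbb Q(\sqrt{-3d})$. Apply (2.4), first replacing $F_p$ by $\mathbf 1_{\rm ur}$ for $p>P$, and let $P\to\infty$. By the local formulas below and (3.3), the terms on both sides are $O_{\phi,v}(|D_K|^{-\Re v})$, uniformly in $P$. This justifies the limit. Summing over $d$, we obtain $\sum_K^*\prod_\ell F_\ell^\dagger(K)$.

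*The local step.* Let $p\notin S$. If $p\mid d$, both local groups $H^1$ vanish, both types are $(1^21)$, and $F_p^\dagger=F_p$.

If $p\nmid d$, the unramified classes give unramified algebras. The other classes give type $(1^3)$, for which $|D_K|_p^v=x$. Write $h=|H^0(\mathbb Q_p,M_d)|$, and let $\Delta$ be the indicator of the zero class. Then
$$\lambda=h\Delta-\mathbf 1_{\rm ur},\qquad\mathbf 1_{(1^3)}=1-\mathbf 1_{\rm ur}.$$
The same formulas hold for the dual module, with its own $h'$. We have $|H^1|=hh'$ and $|H^1_{\rm ur}|=h$, and the two unramified subgroups annihilate each other. Hence
$$\mathbf 1_{\rm ur}^\dagger=\mathbf 1_{\rm ur},\qquad(h\Delta)^\dagger=1,\qquad1^\dagger=h'\Delta.$$
So $\dagger$ interchanges $\lambda$ and $\mathbf 1_{(1^3)}$.

Define $\mathcal T$ by $(|D_K|_p^vf)^\dagger=|D_K|_p^v\,\mathcal Tf$. Suppose that $f$ equals $a+b\lambda$ on unramified algebras and $b'$ on type $(1^3)$. Then $\mathcal Tf$ equals $a+xb'\lambda$ on unramified algebras and $b/x$ on type $(1^3)$. Its value on type $(1^21)$ is unchanged. Lemma 5 now gives
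$$\mathcal T\eta_1=\eta_1,\qquad\mathcal T\eta_T=x\eta_\lambda,\qquad\mathcal T\eta_\lambda=x^{-1}\eta_T,\qquad\mathcal T\chi^2=\chi^2.$$
Also $\mathcal T\chi=(\frac{-3}p)\chi$, because $\chi=\chi_d(p)\mathbf 1_{\rm ur}$. Together with Lemma 4 and (3.1), these formulas yield
$$p^{4k_pv}\,\mathcal T\eta_{\hat\phi_p}=p^{e(\phi_p)(2v-1)}\phi_p^\vee.$$

*The remaining places.* Put $G=F_\infty^\dagger\prod_{p\in S}|D_K|_p^{-v}F_p^\dagger$. The factor $F_\infty^\dagger$ is a constant multiple of an entry of $\mathbf M(v)$, so it is moderate and vanishes at $v=1$. For $p\in S$, the series $\eta_{\hat\phi_p}$ is dominated by a multiple of $\eta_1$, which converges for $|x|<p^{-1/3}$. Thus $G$ has the stated properties. ∎

## 4. Reducible algebras

**Lemma 7.** Let $g(K)$ depend only on the sign of $D_K$ and on $(K_p)_{p\in S}$. For $p\notin S$, let $f_p$ be a function of the splitting type with $|f_p-1|\le Cp^{-1-\delta}$, where $\delta>0$. Then
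$$(w-1)\sum\nolimits^*_{K,\,\rm red}|D_K|^{-w}g(K)\prod_{p\notin S}f_p(K)$$
extends holomorphically to $\Re w>1/2$. For $\Re w\ge1/2+\varepsilon$ it is $O_{C,\delta,\varepsilon}(\max|g|\,(1+|w|)^2)$.

If $g$ and the $f_p$ depend holomorphically on parameters, which may include $w$, and the hypothesis holds locally uniformly, then the extension is jointly holomorphic.

*Proof.* Up to a multiple of the single term $d=1$, the sum is half a sum over fundamental discriminants $d$. The splitting type is determined by $\chi_d(p)$, so $f_p=a_p+b_p\chi_d(p)+c_p\chi_d(p)^2$ with $a_p-1,b_p,c_p\ll p^{-1-\delta}$. Hence
$$\prod_{p\notin S}f_p=\sum_{m,r}\alpha(m,r)\chi_d(mr^2),\qquad\alpha(m,r)\ll(mr)^{-1-\delta/2},$$
where $mr$ is squarefree and prime to $S$.

Write $d=d_0k$, with $k$ positive, squarefree and prime to $S$, and with $d_0$ in a finite set. For fixed $d_0$, both $g$ and the condition that $d$ be fundamental depend only on the square class of $k$ in $\prod_{p\in S}\mathbb Z_p^\times$. We detect this class by real characters $\psi$.

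For fixed $m,r$, the sum over $d$ is then a combination of $O(1)$ products
$$\prod_{p\notin S,\ p\nmid r}\Big(1+\psi(p)\Big(\frac pm\Big)p^{-w}\Big).$$
Each is $L(w,\psi_m)/\zeta(2w)$ times a finite Euler product of size $O((mr)^{\delta/4})$. Here $\psi_m$ is a primitive real character whose conductor is a bounded multiple of $m$. By (2.2), the sum over $m,r$ converges absolutely for $\Re w\ge1/2+\varepsilon$, with the stated bound. The only pole comes from $\psi_m=1$. ∎

In particular, by (3.3), for the weights of Proposition 6 the function $(w-1)(w-\frac56)\xi^\pm_{\rm fld}(w,\phi)$ is moderate on $\Re w>1/2$. Both residues of $\xi^\pm_{\rm fld}$ are given by (S3).

## 5. Proof of Theorem 2

In this section $S=\{2,3\}$. For $\theta>1$, let $H(\theta)$ be the assertion that, for some $A$,
$$\sum_{K\text{ field},\ |D_K|\le X}|L(\tfrac12+it,K)|^2\ll X^\theta(1+|t|)^A.$$
The convexity bound gives $H(\theta)$ for $\theta>3/2$.

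The assertion $H(\theta)$ implies the same bound at $\sigma+it$ for every $\sigma\ge1/2$. To see this, apply the Phragmén–Lindelöf principle on $1/2\le\sigma\le2$ to $\sum c_KL(s,K)$, where $\sum|c_K|^2=1$.

**Lemma 8.** Assume $H(\theta_0)$, where $1<\theta_0<\theta<2$. Let $U$ be a smooth real function supported in $[1/2,2]$. Put
$$B_{N,t}(K)=\sum_{(n,6)=1}\frac{\mu^2(n)\lambda_K(n)}{n^{1/2+it}}\,U\Big(\frac nN\Big),$$
where $\lambda_K$ is multiplicative. For $N,Y\ge1$,
$$\sum_{K\text{ field},\ |D_K|\le Y}|B_{N,t}(K)|^2\ll(1+|t|)^A(NY)^\varepsilon\big(Y+Y^{5/6}N^{1/3}+Y^{1/2}N+Y^{1-\theta}N^{4\theta-2}\big).$$

*Proof.* We treat each sign separately. Put $b(n)=n^{-1/2-it}U(n/N)$. Below, $n_1,n_2$ are squarefree and prime to $6$. Let $\phi_{n_1,n_2}$ be the weight with components $\lambda^{v_p(n_1n_2)}$, and set
$$\Xi(w)=\sum_{n_1,n_2}b(n_1)\overline{b(n_2)}\,\xi^\pm(w,\phi_{n_1,n_2}).$$
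This series counts each cubic ring $R$ with the nonnegative weight $|\sum_nb(n)\lambda_R(n)|^2$.

Choose $W\in C_c^\infty(0,\infty)$ with $W\ge0$ everywhere and $W\ge1$ on $[1,16]$. Let $\widetilde W$ be its Mellin transform. If $|D_K|\le Y$, some order $\mathbb Z+2^k\mathcal O_K$ has absolute discriminant $16^k|D_K|\in[Y,16Y]$. That order has weight $|B_{N,t}(K)|^2$. So it suffices to bound
$$\frac1{2\pi i}\int_{(2)}\widetilde W(w)Y^w\,\Xi_{\rm fld}(w)\,dw.$$

Move the contour to $\Re w=1/2+\varepsilon$, and write $\Xi_{\rm fld}=\Xi-\Xi_{\rm red}$ there. Move the integral containing $\Xi$ further to $\Re w=1-\theta$. By (S1), this second shift crosses no pole. There are four contributions.

*(i) The residues.* Write $n_j=gm_j$ with $g=(n_1,n_2)$. By (S3), (2.3) and (3.3), the residue at $w=\kappa$ is
$$\ll Y^\kappa N^{-1+\varepsilon}\sum_{g\le2N}\Big(\sum_{m\le2N/g}m^{-a}\Big)^2,$$
where $a=1$ for $\kappa=1$ and $a=1/3$ for $\kappa=5/6$. The total is $\ll N^\varepsilon(Y+Y^{5/6}N^{1/3})$.

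*(ii) The term $\Xi_{\rm red}$.* Let $\beta_1,\beta_2$ be the Mellin transforms of $b,\bar b$. Thus
$$\beta_1(s)=N^{s-1/2-it}\,\widetilde U(s-\tfrac12-it),$$
and $\beta_2$ is obtained by changing the sign of $t$. By Mellin inversion, $\Xi_{\rm red}(w)$ is the integral against $\beta_1(s_1)\beta_2(s_2)/(2\pi i)^2$, over $\Re s_j=1+\varepsilon$, of
$$\sum\nolimits^\pm_{K,\,\rm red}|D_K|^{-w}\prod_{p\le3}\eta_1\prod_{p\ge5}\big(\eta_1+(p^{-s_1}+p^{-s_2})\eta_\lambda+p^{-s_1-s_2}\eta_{\lambda^2}\big),$$
with $x=p^{-2w}$. For $\Re w\ge1/2+\varepsilon$, the Euler factors are $1+O(p^{-1-\varepsilon})$ by (3.3). Lemma 7 bounds this contribution by $O(Y^{1/2+\varepsilon}N^{1+2\varepsilon})$.

*(iii) Fields on the dual side.* Put $v=1-w$, so that $\Re v=\theta$. Proposition 6 and Mellin inversion give
$$\Xi(1-v)=\sum\nolimits_K^*\frac{G(K;v)}{|D_K|^v}\iint_{\Re u_j=1+\varepsilon}E_K\prod_{j=1}^2\beta_j(u_j+2v-1)\frac{du_j}{2\pi i},\tag{5.1}$$
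where, with $x=p^{-2v}$,
$$E_K=\prod_{p\ge5}\big(\eta_1+(p^{-u_1}+p^{-u_2})\eta_\lambda+p^{-u_1-u_2}(\lambda^2)^\vee\big).$$

For $\Re u_j\ge1/2+\varepsilon$, each factor is $1+\lambda(p^{-u_1}+p^{-u_2})+O(p^{-1-2\varepsilon})$. So $E_K$ is $L(u_1,K)L(u_2,K)$ times a holomorphic function that is bounded in this region, uniformly in $K$.

For fields $K$, move both contours to $\Re u_j=1/2+\varepsilon$. Since $\theta>\theta_0$, the hypothesis and Cauchy's inequality give
$$\sum_{K\text{ field}}|D_K|^{-\theta}|L(u_1,K)L(u_2,K)|\ll(1+|u_1|+|u_2|)^A.$$
The transforms $\widetilde U$ and $\widetilde W$ decay rapidly. So this contribution is
$$\ll(1+|t|)^AY^{1-\theta}N^{4\theta-2+2\varepsilon}.$$

*(iv) Non-fields on the dual side.* In this part of (5.1), keep $\Re u_j=1+\varepsilon$. By Lemma 7, the sum over $K$ continues to $\Re v>1/2$. It has no pole at $v=1$, because $G(K;1)=0$. Move the $v$-contour to $\Re v=1/2+\varepsilon$. The contribution is $O(Y^{1/2}N^{1+6\varepsilon})$. ∎

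We now pass to $L$-values. Let $K$ be a field with $|D_K|\le X$, and let $s=1/2+it$. Shifting a contour and using (2.1) gives
$$|L(s,K)|\le\frac1\pi\bigg|\int_{(4)}|D_K|^{z/2}\frac{\Gamma_\pm(s+z)}{\Gamma_\pm(s)}L(s+z,K)\,e^{z^2}\frac{dz}z\bigg|.$$
Write
$$L(u,K)=J_K(u)\sum_{(n,6)=1}\mu^2(n)\lambda_K(n)n^{-u}.$$
The function $J_K$ is holomorphic and uniformly bounded for $\Re u\ge1/2+\varepsilon$. Indeed, its Euler factors are $1+O(p^{-2\Re u})$, and $|\lambda p^{-u}|\le2/\sqrt5<1$ for $p\ge5$.

Split the sum over $n$ by a smooth partition of unity $U_0(n/N)$, with $N=1,2,4,\dots$. In each piece take $\Re z=c_N$, where $c_N=\varepsilon$ if $N\le\sqrt X$ and $c_N=4$ otherwise. Stirling's formula gives
$$|L(s,K)|\ll(1+|t|)^4\sum_N\Big(\frac{\sqrt X}N\Big)^{c_N}\int_{\mathbb R}e^{-\tau^2/2}|B_{N,t+\tau}(K)|\,d\tau,$$
where $B$ is formed with $U(y)=y^{-c_N}U_0(y)$.

Apply Minkowski's inequality and Lemma 8, with any $Y\in[X,X^2]$. The square root of the bound in Lemma 8 increases with $N$, and grows no faster than $N^{3+\varepsilon}$. So, up to a factor $X^\varepsilon$, the sum over $N$ is controlled by $N=\sqrt X$. We obtain
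$$\sum_{K\text{ field},\ |D_K|\le X}|L(\tfrac12+it,K)|^2\ll(1+|t|)^AX^\varepsilon\big(Y+Y^{1-\theta}X^{2\theta-1}\big).$$

Take $Y=X^{2-1/\theta}$. As $\theta$ may be arbitrarily close to $\theta_0$, we have shown that $H(\theta_0)$ implies $H(\theta')$ for every $\theta'>2-1/\theta_0$. The infimum $\theta_*\ge1$ of the admissible exponents therefore satisfies $\theta_*\le2-1/\theta_*$. Hence $\theta_*=1$, which proves Theorem 2. ∎

Theorem 2 and (2.2) imply that, for fixed $\sigma>1$,
$$\sum\nolimits_K^*|D_K|^{-\sigma}\,|(s-1)^2L(s,K)|\ll(1+|s|)^A\qquad(\Re s\ge\tfrac12).\tag{5.2}$$

## 6. The double Dirichlet series

Let $\mathbf 1_\Sigma$ be the indicator of the local conditions. For $\Re s,\Re w>1$ and $\kappa\in\{1,5/6\}$, put
$$\mathcal A(s,w)=\sum\nolimits^\pm_{K,\,\rm fld}\mathbf 1_\Sigma(K)\frac{L(s,K)}{|D_K|^w},\qquad R_\kappa(s)=c_\kappa\prod_p\mathbb E_{\kappa,p}\big[\mathbf 1_{\Sigma_p}L_p(s)\big].$$
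Also put $\Pi(s,w)=\prod_\kappa(w-\kappa)(s+w-\frac12-\kappa)$.

**Theorem 9.** The function $\Pi\mathcal A$ has a moderate extension to
$$\Re w>\tfrac34,\qquad\Re(s+w)>\tfrac54.$$
We have $\mathcal A(s,w)=\mathcal X(s)\mathcal A(1-s,s+w-\frac12)$. For $\Re s>1$, the residue of $\mathcal A$ at $w=\kappa$ is $R_\kappa(s)$.

To prove this, we introduce two independent sieve variables $t_1,t_2$. Put
$$r_p=p^{-2w}+p^{1-2s-2w}-p^{-t_1}-p^{-t_2}$$
and
$$Z(s,w,t_1,t_2)=\sum\nolimits^\pm_{K,\,\rm fld}\mathbf 1_\Sigma(K)\frac{L(s,K)}{|D_K|^w}\prod_{p\notin S}\big(1+\lambda_K(p)r_p\big).$$
The term $p^{-2w}$ undoes the maximality sieve to first order. The second term makes $r_p$ invariant under $(s,w)\mapsto(1-s,s+w-\frac12)$. The last two terms restore the sieve:
$$\mathcal A(s,w)=Z(s,w,2w,2s+2w-1).\tag{6.1}$$

Fix a small $\delta>0$, and let $\Omega$ be the tube
$$\Re s>1+\delta,\qquad\Re w>\tfrac12+\delta,\qquad\Re t_j>\tfrac32+\delta.$$

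**Lemma 10.** Let $p\notin S$. There are holomorphic functions $a_{p,\phi}\ll p^{-1-e(\phi)/2-\delta}$ on $\Omega$, independent of $K$, such that with $x=p^{-2w}$,
$$L_p(s)(1+\lambda r_p)=\eta_1+p^{-s}\eta_\lambda+\sum_{\phi\in\mathcal B}a_{p,\phi}\eta_\phi.$$

*Proof.* Put $y=p^{-s}$ and $r=r_p$. On $\Omega$ we have $x,y,r\ll p^{-1-\delta}$ and $r-x\ll p^{-3/2-\delta}$. On algebras, $\lambda^2=\lambda+\chi+\chi^2$. Hence the left side is
$$1+(y+r)\lambda+y^2(\lambda+\chi^2)+yr(\lambda+\chi+\chi^2)+h,$$
where $h=O(p^{-3-\delta})$ is a function of the splitting type, holomorphic on $\Omega$.

The functions $1,\lambda,\chi,\chi^2,\mathbf 1_{(1^21)}$ form a basis for the functions of the splitting type. By (3.2), each is a combination of the $\eta_\phi$ with bounded holomorphic coefficients, and only the last involves $\eta_T$.

Thus $h$ contributes $O(p^{-3-\delta})$ to every coefficient. The two quadratic terms contribute nothing to the coefficient of $\eta_T$, and $O(p^{-2-\delta})$ to the others. Finally, (3.2) gives
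$$1+(y+r)\lambda=\big(1+O(p^{-1-\delta})\big)\eta_1+\big(y+r-x+O(p^{-2-\delta})\big)\eta_\lambda+O(p^{-2-\delta})\,\eta_{\chi^2}.$$
The bound for $r-x$ finishes the proof. ∎

**Proposition 11.** The function $(w-1)(w-\frac56)Z$ has a moderate extension to $\Omega$. Moreover,
$$\operatorname{Res}_{w=\kappa}Z=c_\kappa\prod_{p\in S}\mathbb E_{\kappa,p}\big[\mathbf 1_{\Sigma_p}L_p(s)\big]\prod_{p\notin S}\mathbb E_{\kappa,p}\big[L_p(s)(1+\lambda r_p)\big]\Big|_{w=\kappa}.$$

*Proof.* We let the coefficients $a_{p,\phi}$ depend on a separate point $\mathbf z=(s',w',t_1,t_2)\in\Omega$, and we add one more variable $\tau$. Summing over fields and non-fields, define
$$\mathcal Z(s,w,\tau;\mathbf z)=\sum\nolimits_K^\pm|D_K|^{-w}\prod_{p\in S}\mathbf 1_{\Sigma_p}L_p(s')\prod_{p\notin S}\Big(\eta_1+\frac{\eta_\lambda}{p^s}+\sum_{\phi\in\mathcal B}\frac{a_{p,\phi}(\mathbf z)}{p^{e(\phi)\tau}}\eta_\phi\Big),\tag{6.2}$$
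with $x=p^{-2w}$. By Lemma 10, $Z$ is the value of $\mathcal Z_{\rm fld}$ at $\tau=0$, $s'=s$, $w'=w$.

We claim that
$$(w-1)(w-\tfrac56)(s-1)^2(s+2w-2)^2\,\mathcal Z\tag{6.3}$$
is moderate on $\mathcal U_j\times\Omega$ for each of the following three tubes.

*The tube $\mathcal U_1$: $\Re s>\frac12$, $\Re w>1$, $\Re\tau>-\frac12-\frac\delta4$.*

Since $e(\phi)\le3$, the factor at $p\notin S$ is $1+\lambda p^{-s}+O(p^{-1-\delta/4})$. So the Euler product equals $L(s,K)$ times a holomorphic function. That function is bounded uniformly in $K$ over compact subsets of the base. The claim follows from (5.2).

*The tube $\mathcal U_2$: $\Re s>4$, $-1<\Re w<2$, $\Re\tau>3$.*

For $\Re w>1$, multiplying out (6.2) gives
$$\mathcal Z=\sum_\phi c(\phi)\,\xi^\pm(w,\phi),\tag{6.4}$$
with coefficients $c(\phi)$ independent of $w$. Here $\phi_p\in\mathcal B$ for $p\notin S$. For $p\in S$, $\phi_p$ is the indicator of the maximal order of an algebra in $\Sigma_p$.

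Use (3.3) on $\Re w=2$, and Proposition 6 with (3.3) on $\Re w=-1$. By (S1) and the Phragmén–Lindelöf principle, throughout the strip we have
$$(w-1)(w-\tfrac56)\xi^\pm(w,\phi)\ll(1+|w|)^A\prod_{p\notin S,\ \phi_p\ne1}Cp^{3e(\phi_p)},$$
uniformly in $\phi$. The sums $\sum_pp^{3-\Re s}$ and $\sum_p|a_{p,\phi}|$ converge. So, after the two poles are cleared, (6.4) converges absolutely on $\mathcal U_2\times\Omega$. This proves the claim there.

*The tube $\mathcal U_3$: $-1<\Re w<0$, $\Re(s+2w)>\frac32$, $\Re(\tau+2w)>\frac12$.*

On $\mathcal U_2\cap\mathcal U_3$, insert Proposition 6 into (6.4), with $v=1-w$. Interchange the sums, which converge absolutely. The result is a finite combination, with bounded coefficients $\prod_{p\in S}L_p(s')$, of series
$$\sum\nolimits_K^*\frac{G(K;v)}{|D_K|^v}\prod_{p\notin S}\Big(\eta_1+\frac{\eta_\lambda}{p^{s+2w-1}}+\sum_{\phi\in\mathcal B}\frac{a_{p,\phi}(\mathbf z)}{p^{e(\phi)(\tau+2w-1)}}\phi^\vee\Big),$$
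now with $x=p^{-2v}$. On $\mathcal U_3$ the Euler factor is $1+\lambda p^{-(s+2w-1)}+O(p^{-1-\delta})$. Extract $L(s+2w-1,K)$ and apply (5.2). This proves the claim on $\mathcal U_3$.

*Convexity.* The tube $\mathcal U_2$ meets both $\mathcal U_1$ and $\mathcal U_3$, which are disjoint. The definitions agree on the overlaps. By §2.4, (6.3) has a moderate extension to the convex hull.

For $a,b>0$, the point $(s,w,\tau)=(1+a,\frac12+b,0)$ is the midpoint of
$$(\tfrac12+2a-3h,\ 1+2b+h,\ -\tfrac12-3h)\quad\text{and}\quad(\tfrac32+3h,\ -h,\ \tfrac12+3h).$$
For small $h>0$ these lie in $\mathcal U_1$ and $\mathcal U_3$ respectively. So the hull contains every point with $\Re s>1$, $\Re w>1/2$ and $\tau=0$. At these points $s-1$ and $s+2w-2$ have positive real part, so we may divide by them.

By Lemma 7, $(w-1)\mathcal Z_{\rm red}$ is moderate for $\Re s>1$, $\Re w>1/2$, $\Re\tau>-1/2$. Subtracting this part and specializing gives the continuation of $Z$.

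*Residues.* On $\mathcal U_2$, apply (S3) term by term in (6.4). At $\kappa=5/6$ the reducible part is holomorphic. At $\kappa=1$, restrict (6.4) to fields and use dominated convergence as $w\to1^+$. In both cases the residue of $\mathcal Z_{\rm fld}$ is $c_\kappa$ times the product of the expectations of the local factors in (6.2).

This product converges absolutely for $\Re s>1$ and $\Re\tau>-1/2$. The identity therefore continues to $\tau=0$, and Lemma 10 gives the stated formula. ∎

*Proof of Theorem 9.* Keep $\Re t_1,\Re t_2>3/2$.

By Theorem 2 and (2.1), the series $Z$ converges absolutely and is moderate on
$$\mathcal R_1:\quad\Re w>1,\quad\Re(s+w)>\tfrac32.$$
On this tube, (2.1) and the invariance of $r_p$ give
$$Z(s,w,t_1,t_2)=\mathcal X(s)\,Z(1-s,s+w-\tfrac12,t_1,t_2).\tag{6.5}$$
Since $\delta$ was arbitrary, Proposition 11 shows that $\Pi Z$ is moderate on
$$\mathcal R_2:\quad\Re s>1,\quad\Re w>\tfrac12.$$
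By (6.5), it is also moderate on
$$\mathcal R_3:\quad\Re s<0,\quad\Re(s+w)>1.$$

The tubes $\mathcal R_2$ and $\mathcal R_3$ are disjoint, and both meet $\mathcal R_1$. Their bases have vertices $(1,\frac12)$ and $(0,1)$. By §2.4, $\Pi Z$ has a moderate extension to
$$\Re w>\tfrac12,\qquad\Re(s+w)>1,\qquad\Re(s+2w)>2,\qquad\Re t_j>\tfrac32.$$

If $\Re w>3/4$ and $\Re(s+w)>5/4$, the point $(s,w,2w,2s+2w-1)$ lies in this tube. The theorem now follows from (6.1), (6.5), the symmetry of $Z$ in $t_1,t_2$, and Proposition 11. ∎

## 7. Proofs of Theorem 1 and Corollary 3

**The residues near $s=1/2$.** With $y=p^{-s}$, we have $L_p(s)=1+\lambda y+(\lambda+\chi^2)y^2+O(|y|^3)$. For $p\notin S$ and $\Re s>1/3$, (2.3) gives
$$\begin{aligned}\mathbb E_{1,p}L_p(s)&=1+y^2+O(|y|/p+|y|^3),\\ \mathbb E_{5/6,p}L_p(s)&=1+p^{-1/3}y+y^2+O(|y|/p+p^{-1/3}|y|^2+|y|^3).\end{aligned}$$
Thus $R_\kappa(s)=\zeta(2s)H_\kappa(s)$, where
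$$\begin{aligned}H_1(s)&=c_1\prod_p(1-p^{-2s})\,\mathbb E_{1,p}[\mathbf 1_{\Sigma_p}L_p(s)],\\ H_{5/6}(s)&=c_{5/6}\,\zeta(s+\tfrac13)\prod_p(1-p^{-2s})(1-p^{-s-1/3})\,\mathbb E_{5/6,p}[\mathbf 1_{\Sigma_p}L_p(s)].\end{aligned}\tag{7.1}$$
Both Euler products converge absolutely for $\Re s>1/3$. So the residue formula of Theorem 9 continues to a punctured neighbourhood of $s=1/2$.

At $s=1/2$ all the Euler factors in (7.1) are positive. Also $c_1>0$, while $c_{5/6}$ and $\zeta(5/6)$ are both negative. Hence $H_\kappa(1/2)>0$ for both values of $\kappa$. With $\gamma$ denoting Euler's constant, define
$$P_\kappa(\ell)=H_\kappa(\tfrac12)\Big(\frac\ell2+2\gamma+\frac{\Gamma_\pm'}{\Gamma_\pm}(\tfrac12)\Big)+H_\kappa'(\tfrac12).\tag{7.2}$$

**The smoothed sum.** Let $\varepsilon$ be small, and let $s=1/2+\alpha$ with $0<|\alpha|<\varepsilon/2$. Mellin inversion gives
$$\sum\nolimits^\pm_{K,\,\rm fld}\mathbf 1_\Sigma(K)L(s,K)\,W\Big(\frac{|D_K|}X\Big)=\frac1{2\pi i}\int_{(2)}\mathcal A(s,w)\widetilde W(w)X^w\,dw.$$
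Move the contour to $\Re w=3/4+\varepsilon$. By Theorem 9, the new integral is $O(X^{3/4+\varepsilon})$, uniformly in $\alpha$. The poles at $w=\kappa$ and $w=\kappa-\alpha$ together contribute
$$\int_0^\infty W\Big(\frac xX\Big)x^{\kappa-1}\Big(R_\kappa(\tfrac12+\alpha)+x^{-\alpha}\mathcal X(\tfrac12+\alpha)R_\kappa(\tfrac12-\alpha)\Big)dx.$$
We have
$$\zeta(1+2\alpha)=\frac1{2\alpha}+\gamma+O(\alpha),\qquad\mathcal X(\tfrac12+\alpha)=1-2\alpha\frac{\Gamma_\pm'}{\Gamma_\pm}(\tfrac12)+O(\alpha^2).$$
So the expression in large parentheses tends to $P_\kappa(\log x)$ as $\alpha\to0$.

Non-Galois cubic fields have trivial automorphism group, so they are counted with weight $1$. There are $O(X^{1/2})$ cyclic cubic fields of discriminant $O(X)$ [Co]. By the convexity bound they contribute $O(X^{3/4+\varepsilon})$. This proves the first formula of Theorem 1.

**The sharp sum.** Take $\varepsilon=1/100$ in the argument above. For $W$ supported in $[1/4,2]$, the error is
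$$O\big(X^{19/25}\max_{j\le J}\|W^{(j)}\|_\infty\big)$$
for some fixed $J\ge1$.

Let $h=X^{-1/(10J)}$, with $X$ large. Choose $0\le W\le1$ equal to $1$ on $[1/2,1]$, supported within distance $h$ of that interval, and satisfying $W^{(j)}\ll h^{-j}$. The error above is then $O(X^{43/50})$.

By [BTT, Theorem 1.1], the two transition ranges contain $O(hX+X^{5/6})=O(hX)$ fields. By Cauchy's inequality and Theorem 2, they contribute $O(h^{1/2}X^{1+\varepsilon})$ for every $\varepsilon>0$. Removing the smoothing from the main term costs $O(hX\log X)$.

This proves the sharp formula, with a power saving, for the range $X/2<|D_K|\le X$. Summing over dyadic ranges completes the proof of Theorem 1. ∎

**Proof of Corollary 3.** Let $n(X)$ count the $K\in\mathcal F$ with $|D_K|\le X$ and $L(1/2,K)>0$. For large $X$, Theorem 1, Cauchy's inequality and Theorem 2 give
$$X\log X\ll\sum_{K\in\mathcal F,\ |D_K|\le X}\max\{L(\tfrac12,K),0\}\ll n(X)^{1/2}X^{1/2+\varepsilon}.$$
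So $n(X)\gg X^{1-2\varepsilon}$. Since $\zeta(1/2)<0$, each of these fields has $\zeta_K(1/2)<0$. ∎
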